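\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\net}{\operatorname{net}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\setlist{itemsep=1pt,topsep=3pt}

\begin{document}

\title{A $(9/5+\eps)$-approximation for the $k$-prize-collecting\\ Steiner tree problem with multiple quotas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$-prize-collecting Steiner tree problem asks for a rooted tree on at least $k$ vertices that minimizes the cost of its edges plus the penalties of the vertices it misses. Pedrosa and Rosado gave a $2$-approximation. We give a deterministic $(9/5+\eps)$-approximation, which remains valid when the tree must meet any fixed number of quotas, each with its own vertex weights. The factor does not depend on the number of quotas, no quota is relaxed, and the loss falls on the edge cost only. One ingredient is an iterated relaxation showing that a linear program for paths with $t$ quotas can be replaced, at no cost, by a fractional solution on a tree plus $t$ edges.
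\end{abstract}

\tableofcontents

\section{Introduction}

When a network need not reach every client, there are two common ways to say whom it should serve. One may charge a penalty for each client left out, or one may prescribe how many clients are to be reached. If the clients belong to several groups, it is natural to prescribe a number for each group.

We study the problem that combines these requirements. We are given a connected graph $G=(V,E)$ with a root $r$, edge costs $c_e\ge0$ and vertex penalties $\pi_v\ge0$. We are also given $t$ weight functions $w_1,\dots,w_t\colon V\to\mathbb Z_{\ge0}$ and quotas $k_1,\dots,k_t$, all written in binary. A tree $T$ is \emph{feasible} if it contains $r$ and $w_i(V(T))\ge k_i$ for every $i$. We want a feasible tree that minimizes $c(T)+\pi(V\setminus V(T))$, and we write $\opt$ for the minimum.

A single quota with unit weights gives the \emph{$k$-prize-collecting Steiner tree problem} ($k$-PCST). Its special cases include the prize-collecting Steiner tree problem (PCST), where $k=0$, and the $k$-minimum spanning tree problem ($k$-MST), where $\pi=0$.

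\subsection{Related works}

Goemans and Williamson~\cite{GW} gave a $2$-approximation for PCST, and Ahmadi et al.~\cite{AGHJM} lowered the factor to $1.7994$. For $k$-MST, Garg's factor $2$~\cite{Garg} was recently improved to $1.94281$ by Gholami et al.~\cite{GHJMY}, who also sketch a refinement to $1.93135$. For the Steiner tree problem, Li et al.~\cite{LZZZ} have just improved the factor $\ln4+\eps$ of Byrka et al.~\cite{BGRS} to $1.288$.

For $k$-PCST, the factors $5$ of Han et al.~\cite{Han} and $4$ of Matsuda and Takahashi~\cite{MT} were superseded by the result of Pedrosa and Rosado~\cite{PR}. They find a tree with $c(T)+2\pi(V\setminus V(T))\le2\,\opt$, and they also treat a single weighted quota.

With several quotas and no penalties we obtain a form of the covering Steiner problem~\cite{KRS}. It contains set cover when $t$ is part of the input, so a constant factor is only possible for bounded $t$, unless $\mathrm P=\mathrm{NP}$. Taking the union of one tree per quota gives a factor proportional to $t$. We know of no earlier factor independent of $t$.

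\subsection{Our results}

Fix $t$ and $\eps>0$. Given a budget $B$ for which a feasible tree of cost at most $B$ exists, we find a feasible tree of cost at most $(9/5+\eps)B$ in deterministic polynomial time (Theorem~\ref{thm:main}). Treating the penalties as one more quota, we obtain a feasible tree with
\[
c(T)+(9/5+\eps)\,\pi(V\setminus V(T))\le(9/5+\eps)\,\opt
\]
(Corollary~\ref{cor:main}). Thus the inequality of Pedrosa and Rosado holds with $9/5+\eps$ in place of $2$, and with any fixed number of quotas in place of one. The factor is also below those of~\cite{GHJMY} for $k$-MST. The exponent of our running time depends on $t$ and $\eps$, and is far larger than that of~\cite{PR}.

\subsection{Algorithm's overview}

Let $T^*$ be a feasible tree within the budget. Following Arora and Karakostas~\cite{AK}, we guess a constant-size set $A$ such that every vertex of $T^*$ is close to $A$. Let $H$ be the subtree of $T^*$ that connects $A$. We run two algorithms and keep the better answer.

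The first algorithm rounds a linear program in which vertices outside $A$ have fractional degree at most two. Its cost is about $2c(T^*)-c(H)$. It is known that trees can match the cost of fractional paths, either in the Lagrangian sense~\cite{CGRT} or in expectation~\cite{BFJ,BN}. We need one tree that meets all the quotas at once. We obtain it by iterated relaxation in the style of~\cite{Jain,SL,GRSZ}, using a rule that merges degree constraints.

The second algorithm connects $A$ and then buys small pieces of trees over a constant number of rounds. As in the relative greedy method~\cite{Zel}, each purchase shortens a comparison solution. Ours is an Euler tour of $T^*$. A vertex of the tour disappears either because it has been bought or because enough weight has been bought elsewhere. The cost is about $\frac74c(T^*)+\frac14c(H)$, and the smaller of the two bounds is at most $\frac95c(T^*)$.

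The pieces come from a prize-collecting subroutine that pays once for the edges the tour uses once, and $3/2$ times for those it uses twice. This subroutine owes two ideas to Li et al.~\cite{LZZZ}: separating the scales so that groups of constant size suffice, and attaching a group to vertices bought earlier. We solve the linear program again after each purchase, as in~\cite{BGRS}, and use harmonic charges, as in~\cite{BGRS,TZ}. Prizes that are too small to be collected at their own scale are stored in a modified metric. A related device appears in the multiscale test of~\cite{GHJMY}.

\subsection{Text organization}

Section~\ref{sec:prelim} introduces the comparison objects used in the analysis. Section~\ref{sec:lp} rounds the linear program. Sections~\ref{sec:small} and~\ref{sec:prize} build the prize-collecting subroutine, and Section~\ref{sec:buy} uses it to meet the quotas. Section~\ref{sec:main} combines the two algorithms, and Section~\ref{sec:final} lists what remains open.

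\section{Definitions and preliminaries}\label{sec:prelim}

Let $n=|V|$ and $t\ge1$, and let $\eps>0$ be a sufficiently small fixed rational. A \emph{constant} may depend on $t$ and $\eps$, but $O(\cdot)$ hides absolute constants only.

We work with the shortest-path distance $d$, which may vanish on distinct vertices. A \emph{graph on $V$} may use any pair of vertices as an edge, and $d(H)$ is its total length. If it is connected, it can be turned into a tree of $G$ that contains its vertices and costs at most $d(H)$. For a function $p$ on $V$ we abbreviate $p(V(H))$ to $p(H)$. To \emph{contract} a set is to identify its vertices and recompute the distances.

We use two standard facts. A minimum Steiner tree for a constant number of vertices can be found in polynomial time~\cite{DW}. An extreme point of a unit cube cut by $j$ linear constraints has at most $j$ fractional coordinates.

\begin{lemma}\label{lem:split}
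Let $T$ be a tree of length $\len(T)$.
\begin{enumerate}[label=(\alph*)]
\item For $\sigma>0$, the vertices of $T$ are covered by at most $1+\len(T)/\sigma$ edge-disjoint subtrees, each of length at most $3\sigma$.
\item Let $\nu$ vertices be designated and let $\ell\ge1$ be an integer. Then $T$ splits into at most $1+\nu/\ell$ edge-disjoint subtrees, and each designated vertex can be assigned to a subtree containing it so that no subtree receives more than $2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), delete the edges longer than $\sigma$ and process each component from the leaves up. Each child hands its parent a subtree of length less than $\sigma$, extended by the connecting edge. The parent gathers these subtrees until their length reaches $\sigma$, sets the union aside, and repeats. It then hands up what is left. For (b), delete no edge and count unassigned designated vertices instead of length.
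\end{proof}

\subsection{Walk systems}

A \emph{walk system} consists of a forest with edge lengths, a map $\phi$ from its vertices to $V$ with $d(\phi(u),\phi(v))\le\len(uv)$ for each edge $uv$, and a family of walks in the forest. Together, the walks traverse each edge at most once in each direction.

Some positions on the walks are \emph{stops}. Different stops have different images, and we identify a stop with its image. The \emph{predecessor} of a stop is the previous stop on its walk, or the start of the walk if there is none. The \emph{leg} of a stop is the part of the walk from its predecessor to it. A set $L$ of stops is \emph{valid for $Y\subseteq V$} if the predecessor of each stop in $L$ is a stop in $L$ or is mapped into $Y$. In that case the legs of $L$ connect $L$ to $Y$.

For $1\le\beta\le2$, let $\nm L_\beta$ be the length of the edges that the legs of $L$ traverse once, plus $\beta$ times the length of those they traverse twice. Give each traversal of an edge $e$ the price $\len(e)$ in the first case and $(\beta-1)\len(e)$ in the second. Let $s_\beta(u)$ be the total price of the leg of $u\in L$. Since $\beta\ge2(\beta-1)$, every $X\subseteq L$ satisfies
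\begin{equation}\label{eq:share}
\nm L_\beta-\nm{L\setminus X}_\beta\ge\sum_{u\in X}s_\beta(u),
\qquad\text{while}\qquad
\sum_{u\in L}s_\beta(u)=\nm L_{2\beta-2}.
\end{equation}
We use~\eqref{eq:share} for $\beta\in\{3/2,7/4,2\}$.

Suppose that sets of vertices are added to $Y$ at given rates. The next lemma shows that every stop can then be removed at rate one, even if it is never added.

\begin{lemma}\label{lem:remove}
Let $L$ be valid for $Y$. Let $M_1,M_2,\ldots\subseteq V$ have rates $x_j\ge0$ with $y_u:=\sum_{j:u\in M_j}x_j\le1$ for all $u\in L$. Put $M_0=\emptyset$ and $x_0=1$. There are random sets $X_j$ with $L\cap M_j\subseteq X_j\subseteq L$ such that $L\setminus X_j$ is valid for $Y\cup M_j$ and
\[
\sum_{j\ge0}x_j\Pr[u\in X_j]=1\qquad\text{for all }u\in L .
\]
If the sets $M_j$ are disjoint and all rates are $1$, then the sets $X_j$ form a fixed partition of~$L$.
\end{lemma}

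\begin{proof}
Process each maximal sequence of consecutive stops of $L$ backwards. Always put $u$ in $X_j$ when $u\in M_j$. If $u$ is last in the sequence, also put it in $X_0$ with probability $1-y_u$.

Otherwise let $u'$ be the next stop. The indices $j$ with $u\notin M_j$ contribute some amount $a\ge1-y_u$ to the sum for $u'$. For each such $j$, if $u'\in X_j$, put $u$ in $X_j$ with probability $(1-y_u)/a$, read as $0$ when $y_u=1$. The sum for $u$ is then $1$. If $u\in X_j$ and $u'\notin X_j$, then $u\in M_j$, which gives validity. In the special case, every probability used is $0$ or $1$.
\end{proof}

\subsection{References}

A \emph{prize instance} $I=(V,d,p,r)$ has prizes $p_v\ge0$. The \emph{value} of a connected graph $H$ on $V$ that contains $r$ is $\val(H)=p(H)-d(H)$.

We compare our solutions with references. A \emph{reference} for $I$ is a rooted tree $R$ with edge lengths and the following additional data.
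\begin{itemize}
\item Each edge is \emph{single} or \emph{double}. The single edges form paths that start at the root and are otherwise disjoint.
\item A map $\phi\colon V(R)\to V$ sends the root to $r$ and has $d(\phi(u),\phi(v))\le\len(uv)$ for each edge $uv$.
\item Each vertex $u$ has a \emph{claim} $q_u\ge0$, and $\sum_{u:\phi(u)=v}q_u\le p_v$ for each $v\in V$.
\end{itemize}
For a part $S$ of $R$, the \emph{charge} $\nm S$ is the length of its single edges plus $3/2$ times the length of its double edges. We write $\nu(S)$ for the number of positive claims in $S$.

\begin{lemma}\label{lem:relink}
Let $L$ be valid for $Y$, and consider a prize instance in which $Y$ is contracted to the root. It has a reference $R$ with $q(R)=p(L\setminus Y)$, $\nm R\le\nm L_{3/2}$, $\len(R)\le\nm L_1$ and $\nu(R)\le|L\setminus Y|$.
\end{lemma}

\begin{proof}
The legs of $L$ form walks that start in $Y$. If two of these walks traverse an edge in opposite directions, let each stop before the edge and continue along the remainder of the other. The edge is no longer used, and the same vertices are visited. After repeating this step, the walks are edge-disjoint.

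Each walk now spans a subtree. The edges it traverses once form the path from its start to its end, and we call them single. Take disjoint copies of the subtrees and identify their starts. For each stop outside $Y$, let one copy claim its prize.
\end{proof}

\section{Rounding a linear program with quotas}\label{sec:lp}

Let $r\in A\subseteq V$. The program $\LP(A)$ has a variable $x_e\ge0$ for each pair $e$ of vertices and a variable $y_v\ge0$ for each vertex. In this section $E$ is the set of pairs, $E[S]$ is the set of pairs inside $S$, and $\delta(v)$ is the set of pairs containing $v$. We minimize $\sum_ed_ex_e$ subject to
\begin{align}
x(E)&=y(V)-1,\label{lp:count}\\
x(E[S])&\le y(S)-y_v&&\text{for }v\in S\subseteq V,\label{lp:sub}\\
y_v&=1&&\text{for }v\in A,\label{lp:forced}\\
\textstyle\sum_vw_i(v)y_v&\ge k_i&&\text{for }1\le i\le t,\label{lp:quota}\\
x(\delta(v))&\le2y_v&&\text{for }v\notin A.\label{lp:deg}
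\end{align}
Constraints \eqref{lp:count} and~\eqref{lp:sub} are the usual ones for subtrees~\cite{Goe}. They imply that $y_v\le1$, that $x_{uv}\le\min\{y_u,y_v\}$, and that the support is connected. A tree containing $A$ satisfies every constraint except possibly~\eqref{lp:quota}, provided that its vertices outside $A$ have degree at most two.

\subsection{Reducing the support}

\begin{lemma}\label{lem:sparse}
If $\LP(A)$ is feasible, one can compute in polynomial time a solution of \eqref{lp:count}--\eqref{lp:quota} that costs at most the optimum of $\LP(A)$ and whose support is a tree plus at most $t$ edges.
\end{lemma}

\begin{proof}
Write
\[
f(S,v)=y(S)-y_v-x(E[S]),\qquad s(X)=\sum_{v\in X}\bigl(2y_v-x(\delta(v))\bigr).
\]
A set $S$ is \emph{tight} if $f(S,v)=0$ for some $v\in S$. By~\eqref{lp:sub}, such a $v$ maximizes $y$ on $S$, and we call all the maximizers \emph{leaders} of $S$. In particular, $V$ is tight. Let $S,S'$ be tight with leaders $v,v'$, and suppose that $v'\in S$. Then
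\begin{equation}\label{eq:union}
f(S\cup S',v)+f(S\cap S',v')=f(S,v)+f(S',v')-x(S\setminus S',S'\setminus S),
\end{equation}
where the last term sums $x$ over the pairs between the two sets. Hence $S\cup S'$ and $S\cap S'$ are tight, with leaders $v$ and $v'$, and the last term vanishes.

\medskip\noindent\textbf{The algorithm.}
We maintain a partition of the vertices into \emph{classes}, with a root class $K_0\supseteq A$. Each other class $K$ comes with a set $U_K\supseteq K$. In place of \eqref{lp:forced} and~\eqref{lp:deg}, we require that $y=1$ on $K_0$ and that, for every other class $K$,
\[
y\text{ is constant on }K,\qquad f(U_K,v)=0\text{ for }v\in K,\qquad s(K)\ge0 .
\]
Initially $K_0=A$, the other classes are singletons, and $U_K=K$. This is $\LP(A)$.

Compute an optimal extreme point and delete the variables that vanish. If some tight set $S$ has leaders in two classes $K$ and $K'$, merge these classes and repeat. If one of them is $K_0$, the merged class is the new root class. Otherwise its set is $U_K\cup S\cup U_{K'}$, which is tight by~\eqref{eq:union}. The current point remains feasible, so the cost never increases. There are fewer than $n$ merges. Since $f(\cdot,v)$ is submodular, each step takes polynomial time~\cite{GLS}.

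\medskip\noindent\textbf{Counting the edges.}
Consider the last extreme point, and let $(V,E)$ now be its support. The leaders of a tight set $S$ are the vertices of $S$ in one class, which we call the class of $S$. Every other class meeting $S$ has a smaller value of $y$.

Let $\mathcal D$ be the space of vectors $(\bar x,\bar y)\in\mathbb R^E\times\mathbb R^V$ such that $\bar y$ is constant on each class and zero on $K_0$, and such that $s(K)$, evaluated at $(\bar x,\bar y)$, is zero for each $K\ne K_0$. Then $\dim\mathcal D\ge|E|$. A tight set $S$ with leader $v$ defines a linear form $f_S=f(S,v)$ on $\mathcal D$, which does not depend on the choice of leader. At an extreme point, these forms and the $t$ quota forms have no common nonzero root in $\mathcal D$. It therefore suffices to show that the forms $f_S$ have rank at most $|V|-1$.

Call a tight set \emph{closed} if it splits no class other than its own, that is, if it contains every other class it meets. For $K\ne K_0$, let $\widehat U_K$ be the union of all tight sets of class $K$. By~\eqref{eq:union} this set is tight. It contains $U_{K'}$ for every other class $K'$ that it meets, again by~\eqref{eq:union}. So it is closed and is a union of classes.

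Suppose that a tight set $S$ splits a class $K$ other than its own. Then $K\ne K_0$, and \eqref{eq:union} gives $f_S=f_{S\cup\widehat U_K}+f_{S\cap\widehat U_K}-f_{\widehat U_K}$. Each set on the right splits fewer classes other than its own than $S$ does. By induction, the closed sets span all the forms.

Now let $S,S'$ be closed sets that \emph{cross}, meaning that they intersect and neither contains the other. If one contains a leader of the other, then $S\cup S'$ and $S\cap S'$ are closed, and $f_{S\cup S'}+f_{S\cap S'}=f_S+f_{S'}$ by~\eqref{eq:union}. Otherwise $X=S\cap S'$ avoids the classes of $S$ and $S'$, so it is a union of classes other than $K_0$. Thus $s(X)\ge0$. For leaders $v,v'$ of $S,S'$ we have
\[
f(S\setminus X,v)+f(S'\setminus X,v')=f(S,v)+f(S',v')-s(X)-x\bigl(X,V\setminus(S\cup S')\bigr).
\]
So $S\setminus X$ and $S'\setminus X$ are tight and closed, and the last term vanishes. Since $s(X)$ vanishes on $\mathcal D$, we get $f_{S\setminus X}+f_{S'\setminus X}=f_S+f_{S'}$.

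Let $\mathcal L$ be a maximal family of pairwise non-crossing closed sets. Suppose its forms do not span all the others, and take a closed set $S$ outside their span that crosses the fewest members of $\mathcal L$. It crosses some $S'\in\mathcal L$. Each of $S\cup S'$, $S\cap S'$, $S\setminus S'$ and $S'\setminus S$ crosses fewer members of $\mathcal L$ than $S$ does~\cite{Jain}. By the preceding paragraph, one of them is closed and outside the span, a contradiction. Singletons have $f_S=0$, and $\mathcal L$ has at most $|V|-1$ other members. Hence $|E|\le|V|-1+t$.
\end{proof}

\subsection{Finding a tree}

We call $A$ a \emph{$\rho$-net} if $r\in A$, every vertex is within distance $\rho$ of $A$, and the pairs of $A$ at distance at most $3\rho$ form a connected graph on $A$.

\begin{lemma}\label{lem:round}
Let $A$ be a $\rho$-net with $\rho\le\eps^2/t$, and let $\LP(A)$ have optimum $C\le2$. One can find in polynomial time a feasible tree of length at most $C+O(\eps)$.
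\end{lemma}

\begin{proof}
Let $F$ be a spanning tree of the support given by Lemma~\ref{lem:sparse}. Restricting $x$ to $F$ gives a solution of \eqref{lp:forced}, \eqref{lp:quota} and
\[
0\le x_e\le y_v\le1\quad(v\in e\in E(F)),\qquad y(V(F))-x(E(F))\le t+1,
\]
with $0\le y\le1$. Replace it by a cheapest extreme point of this system. Link two fractional variables $x_e,y_v$ when $v\in e$ and $x_e=y_v$, and call the resulting components \emph{blocks}. The common value of a block can be shifted without affecting any tight constraint, except for the quotas and the last inequality. So there are at most $t+1$ blocks.

For $0<\xi\le1$, let $F_\xi$ be the forest of vertices and edges with value at least $\xi$. Its number of components is $|V(F_\xi)|-|E(F_\xi)|$, whose integral over $\xi$ is at most $t+1$. Choose $\xi\ge1-\eps$ for which it has at most $(t+1)/\eps$ components.

Each block of value less than $\xi$ spans a subtree of $F$. Cut these subtrees by Lemma~\ref{lem:split}(a) with $\sigma=\eps/t$, and assign each vertex of a block to a piece containing it. Give each piece $Q$ the value $a_Q$ of its block, so that $\sum_Qa_Q\le t+1+2/\sigma$. Move $a$ to an extreme point of the unit cube cut by $t+1$ equations, which keep $\sum_Qa_Q$ and the $t$ fractional weights of the assigned vertices fixed. Do so without increasing $\sum_Qa_Qd(Q)$.

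Take $F_\xi$ and all pieces with $a_Q>0$. This graph meets the quotas and contains $A$. Its length is at most $C/(1-\eps)+3\sigma(t+1)$, and it has $O(t/\eps)$ components. Since $A$ is a $\rho$-net, $O(t/\eps)$ edges of length at most $3\rho$ make it connected.
\end{proof}

\section{Collecting prizes on small branches}\label{sec:small}

A \emph{branch} of a reference consists of an edge at the root and everything below that edge.

\begin{lemma}\label{lem:small}
Fix a constant $\ell$. Given a prize instance, one can find in polynomial time a tree $T$ containing $r$ such that $\val(T)\ge q(R)-\nm R$ for every reference $R$ with at most $\ell$ positive claims in each branch.
\end{lemma}

\begin{proof}
Consider the walk systems that have one walk on a tree with at most $2\ell+2$ vertices, where the length of each edge is the distance between its images. A \emph{column for $Y$} is such a system together with a nonempty set $L$ of stops that is valid for $Y$ and disjoint from $Y$. There are polynomially many columns. Let $P(Y)$ be the optimum of the linear program
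\[
\max\Bigl\{\sum_Lx_L\bigl(p(L)-\nm L_{3/2}\bigr):\ x\ge0,\ \sum_{L\ni v}x_L\le1\text{ for all }v\in V\Bigr\}.
\]

We first show that $p_r+P(\{r\})\ge q(R)-\nm R$. For each claimed vertex other than $r$, designate one vertex of $R$ that claims it. In each branch, repeatedly remove undesignated leaves. Then suppress the undesignated vertices of degree two, except the end of the single path. Traverse the remaining tree depth first, following the single path last and ending there, and stop at the first visit to each designated vertex. This gives disjoint columns with the required total.

Next we show that if $P(Y)>0$, then some column $L$ satisfies
\begin{equation}\label{eq:step}
p(L)-\nm L_1+P(Y\cup L)\ge P(Y).
\end{equation}
Let $x$ be optimal, with support $L_1,L_2,\dots$ and values $x_1,x_2,\dots$. Apply Lemma~\ref{lem:remove} to each column $L$ of the support, using the sets $M_j=L_j$ with rates $x_j$. For $j\ge0$, replace every $L$ by the random set $L\setminus X_j$, dropping empty sets, and take expectations. This gives a feasible solution for $P(Y\cup M_j)$. Let $v_j$ be its objective value.

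Every stop is removed at total rate $1$. By~\eqref{eq:share} with $\beta=3/2$,
\[
\sum_{j\ge0}x_j\bigl(v_j-P(Y)\bigr)\ge\sum_{j\ge1}x_j\bigl(\nm{L_j}_1-p(L_j)\bigr).
\]
We have $v_0\le P(Y)$ and $v_j\le P(Y\cup L_j)$, so some $L_j$ satisfies~\eqref{eq:step}.

The algorithm starts with $Y=\{r\}$. While $P(Y)>0$, it finds a column satisfying~\eqref{eq:step}, buys the edges of its legs at cost $\nm L_1$, and adds $L$ to $Y$. Summing~\eqref{eq:step} over the at most $n$ steps gives a value of at least $p_r+P(\{r\})$.
\end{proof}

\section{Collecting prizes in general}\label{sec:prize}

We now remove the bound on the branches. The algorithm passes through levels of increasing scale. At each level it forms clusters, contracts them, and stores the remaining prizes in a new metric.

Fix an integer $h\ge1/\eps$ with $h^22^{-h}\le\eps^2$, and put $K=2h+2$. A large constant $\ell$ is chosen in Section~\ref{sec:levels}. A level receives a prize instance $I$ and a \emph{scale} $z>0$. We put
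\[
b=Kz,\qquad D=4b/\eps,\qquad\Delta=5hD.
\]
The \emph{worth} of a part $S$ of a reference is $W(S)=q(S)-\nm S-\eps\len(S)$.

\subsection{Clusters}

A \emph{cluster} consists of a nonempty set $P$ of vertices, which it \emph{owns}, and a connected graph $H$ on $V$ that contains $P$. Its \emph{gain} is $g=p(P)-d(H)$. We maintain clusters that own disjoint sets, one of them owning $r$. The other vertices are \emph{free}. The \emph{score} is the sum of $g-b$ over all clusters. Starting from the cluster $\{r\}$, we apply the following moves as long as one of them increases the score by at least $z$.

\begin{description}
\item[Merge.] Choose two clusters, a vertex owned by each, and at most $K\ell$ free vertices. Join the chosen vertices by a minimum Steiner tree. The resulting cluster owns the two old sets and the chosen free vertices.

\item[Rebuild.] Choose one cluster or none. Let $P$ consist of the free vertices and those owned by the chosen cluster. Put $o=r$ if $r\in P$, and otherwise let $o$ be a new vertex. Add a virtual edge of length $b$ from $o$ to every vertex, and set the prizes outside $P$ to zero. Apply Lemma~\ref{lem:small}, with root $o$ and parameter $2\ell$, to the resulting distances. Expand the answer into a tree of ordinary and virtual edges, and delete the virtual ones. Each component that meets $P$ becomes a cluster owning its vertices in $P$. These clusters replace the chosen one.
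\end{description}
If Lemma~\ref{lem:small} returns the value $v$, the new clusters contribute at least $v$ to the score when $o\ne r$, and at least $v-b$ when $o=r$. Always $v\ge0$. Hence, when the process stops, the cluster of $r$ has gain at least $-z$ and all other gains are nonnegative.

Fix the final clusters and a reference $R$. A vertex of $R$ is \emph{colored} by a cluster if it has a positive claim and the cluster owns its image. The root of $R$ is always colored by the cluster of $r$.

\begin{lemma}\label{lem:cluster}
\begin{enumerate}[label=(\alph*)]
\item Let $S_1,S_2,\ldots$ be disjoint subtrees of $R$ whose colored vertices all have the color of one cluster, with gain $g$. Then $\sum_j\bigl(W(S_j)-b(1+\nu(S_j)/\ell)\bigr)\le g+z$.
\item Let $S$ be a subtree of $R$ with at most one edge at the root, and disregard the claims of its colored vertices. If $W(S)\ge-z$, then $\len(S)$ and $q(S)$ are at most $D(1+\nu(S)/\ell)$.
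\end{enumerate}
\end{lemma}

\begin{proof}
For (a), split the subtrees by Lemma~\ref{lem:split}(b), designating the positive claims, and take disjoint copies of the pieces. If the top vertex of a piece is the root of $R$, then $o=r$ in the rebuild of this cluster, and we identify the top with $o$. In any other piece, the single edges form a path from the top, and we join the top to $o$ by a single edge of length $b$. The result is a reference for the rebuild, with at most $2\ell$ positive claims in each branch. Since the move is not accepted, (a) follows.

For (b), join every piece to $o$ and consider the rebuild of no cluster. This gives $q(S)-\nm S\le b(1+\nu(S)/\ell)+z$. Together with $W(S)\ge-z$, it yields $\eps\len(S)\le2b(1+\nu(S)/\ell)$. The bound on $q(S)$ then follows from $\nm S\le\frac32\len(S)$.
\end{proof}

\subsection{The next instance}

A \emph{link} is a sequence of vertices $x_0,\dots,x_{m+1}$, with $m\le\ell$, together with sets $P_1,\dots,P_m$ of at most $\ell$ vertices each. We require that a minimum Steiner tree $H_i$ for $P_i\cup\{x_i\}$ has length at most $b$. For $0\le i<j\le m+1$, let
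\[
\net(i,j)=\sum_{i\le a<j}d(x_a,x_{a+1})+\sum_{i<a<j}d(H_a)-p\Bigl(\bigcup_{i<a<j}P_a\Bigr).
\]
Let $\omega$ be the maximum of $\sum(\net(i,j)-z)$ over all families of intervals $[i,j]$ with disjoint interiors. The empty family is allowed, so $\omega\ge0$. We regard the link as an edge from $x_0$ to $x_{m+1}$ of length $\omega+z+2b$.

The next instance $I'=(V',d',p',r')$ is obtained by adding all links to $(V,d)$ and contracting each owned set to a point. The point of a cluster with gain $g$ gets the prize $\max\{g,0\}$. The free vertices get prize zero, and $r'$ is the point of the cluster of $r$. There are polynomially many links.

Different links may count the same prize. The next lemma shows that this does no harm.

\begin{lemma}\label{lem:lift}
From a solution $T'$ of $I'$ one can compute in polynomial time a solution of $I$ with value at least $\val(T')-z$.
\end{lemma}

\begin{proof}
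Expand the edges of $T'$ into ordinary edges and links, and take a spanning tree of the result. Suppose it has $\lambda$ links. We build a graph on $V$. Start with the ordinary edges of this tree, the ends of its links, and the graphs of the clusters on it. This graph has at most $\lambda+1$ components. Call the vertices owned by these clusters \emph{taken}.

Process the links one at a time, starting each with $i=0$ and $a_0=x_0$. Let $j>i$ be the first index for which $P_j$ contains a taken vertex $a_j$. If there is none, let $j=m+1$ and $a_j=x_{m+1}$. If $a_i$ and $a_j$ lie in different components, add the path $a_i,x_i,\dots,x_j,a_j$ and the trees $H_a$ with $i<a<j$, and declare the corresponding sets $P_a$ taken. In either case, continue from $i=j$ until the link ends.

At the end, the two ends of each link are connected, and so the graph is connected. The sets $P_a$ of an addition contain no vertex taken earlier. Hence its length minus the newly taken prize is at most $\net(i,j)+2b$. Each addition joins two components, so there are at most $\lambda$ additions. Their total net cost is at most $\sum\omega+\lambda(z+2b)$, which is the total length of the links. The further loss $z$ accounts for a negative gain of the cluster of $r$.
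\end{proof}

\subsection{The next reference}

For a reference $R$, define
\[
\Gamma_R(z)=\max_{\cF}\Bigl(\sum_{S\in\cF}W(S)-z(|\cF|-1)\Bigr),
\]
where $\cF$ ranges over the families of vertex-disjoint subtrees of $R$, one of which contains the root. Fix an optimal $\cF$ for each $z$, and let $N(z)=|\cF|-1$. Clearly
\begin{equation}\label{eq:gamma}
W(R)\le\Gamma_R(z)\le q(R),\qquad \Gamma_R(z/2)\ge\Gamma_R(z)+zN(z)/2.
\end{equation}

\begin{lemma}\label{lem:next}
For every reference $R$ for $I$ there are a reference $R'$ for $I'$ and numbers $M\ge0$ and
$\eta=O\bigl(\Delta\,(N(z)+1+\nu(R)/\ell)+\eps M\bigr)$ such that
\begin{enumerate}[label=(\roman*)]
\item $W(R')\ge W(R)-\eta$;
\item $\len(R')\le\len(R)-M+\eta$;
\item $\Gamma_{R'}(z')\le\Gamma_R(z')+\eta$ for all $z'>0$;
\item $z\,\nu(R')\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N=N(z)$ and $\nu=\nu(R)$, and let $\cF$ be the optimal family. We will contract most of each tree of $\cF$ onto clusters, and replace the paths between these trees by links.

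\medskip\noindent\textbf{Step 1: the trees of $\cF$.}
Let $T\in\cF$ have a colored vertex, and let $T^\circ$ be the smallest subtree containing all its colored vertices. The \emph{nodes} are the colored vertices and the vertices of degree at least three in $T^\circ$. They divide $T^\circ$ into paths, called \emph{strands}. The \emph{body} of a strand consists of its edges, its inner vertices, and everything in $T$ that hangs from these vertices. A component of $T-V(T^\circ)$ that hangs from a node, with its connecting edge, is also a body.

Bodies contain no colored vertex. Deleting the body of a strand from $T$ creates one more tree, and deleting a hanging body creates none. By the optimality of $\cF$, their worths are at least $-z$ and at least $0$, respectively. A body is \emph{large} if it has more than $\ell$ positive claims, and \emph{small} otherwise. The number $\Lambda$ of large bodies is at most $\nu/\ell$. By Lemma~\ref{lem:cluster}(b), a small body has length at most $2D$.

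Give each strand with a small body the \emph{capped length} $\min\{\len,z\}$, and give the other strands infinite capped length. Two nodes of different colors are at capped distance more than $b-z$. Indeed, otherwise take the path between them, and add the bodies of its strands of length at least $z$. These bodies claim at most $K\ell$ vertices, all free, and each has length minus claims at most $z$. So a merge would increase the score by at least $z$.

The \emph{depth} of a node is its capped distance to the nearest colored node. A node is \emph{deep} if its depth is at least $hz$. We call the following parts \emph{scraps}:
\begin{itemize}
\item each tree of $\cF$ without a colored vertex;
\item each deep node together with the bodies hanging from it;
\item every other body that is large or belongs to a strand with a deep end.
\end{itemize}
The components left in the trees of $\cF$ after deleting the scraps are the \emph{cores}.

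A shortest capped path from a node of a core to a colored node stays in that core. Two nodes joined by a strand of a core have nearest colored nodes at capped distance less than $(2h+1)z=b-z$ from each other. Hence each core has exactly one color. Every vertex of a core is within distance $2D+h(2D+z)\le\Delta$ in $R$ of a colored vertex of that core.

\medskip\noindent\textbf{Step 2: there are few scraps.}
Let $U_i$ be the set of nodes of depth at least $iz$, where $i\ge1$. These nodes have degree at least three in their trees $T^\circ$. So at least $|U_i|$ nodes outside $U_i$ are joined to $U_i$ by a strand. At most $\Lambda$ of them are joined only by strands with large bodies, and the others have depth at least $(i-1)z$. Thus $|U_{i-1}|\ge2|U_i|-\Lambda$ for $i\ge2$.

To bound $|U_1|$, root each $T^\circ$ at a colored node. Every uncolored node has two child strands. It starts a path of its own along one of them, and passes a path arriving from above along the other. This gives edge-disjoint paths from the uncolored nodes to colored ones. The path of a node in $U_1$ has length at least $z$ or uses a strand with a large body. So $|U_1|\le\len(\cF)/z+\Lambda$, and therefore
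\[
|U_{h-1}|\le\Lambda+2^{2-h}\len(\cF)/z .
\]
A strand with a small body and a deep end has both ends in $U_{h-1}$, so there are at most $|U_{h-1}|$ such strands. Hence the number $s$ of scraps is at most $N+\Lambda+2|U_{h-1}|$. Since $\Delta/z=O(h^2/\eps)$, our choice of $h$ gives
\begin{equation}\label{eq:scraps}
\Delta s=O\bigl(\Delta(N+\nu/\ell)+\eps\len(\cF)\bigr).
\end{equation}

Every scrap has worth at least $-z$. By Lemma~\ref{lem:cluster}(b), the total length and the total claim of the scraps are at most $D(s+\nu/\ell)$. There are at most $N+1+s$ cores, and at most $2s$ incidences between cores and edges of scraps.

If $j$ edges of scraps leave a core $C$, then $W(C)\ge-jz$. Otherwise we could improve $\cF$ by deleting $C$ and these edges, keeping the root of $R$ if it lies in $C$.

\medskip\noindent\textbf{Step 3: the rest of $R$.}
Contract the trees of $\cF$ and take the smallest subtree containing the contracted vertices. Cut it at those vertices, at its branching vertices, and wherever single edges meet double ones. This gives at most $4N$ paths, called \emph{segments}. Let $M$ be $\len(R)$ minus their total length, so that $M\ge\len(\cF)$.

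A subtree that hangs from a tree of $\cF$ and meets no segment has worth at most $0$, counting its connecting edge. Every subtree disjoint from $\cF$ has worth at most $z$. Both facts follow from optimality.

For an uncontracted vertex $v$ on a segment, the \emph{tuft} of $v$ consists of $v$ and all subtrees that hang from it off the segments. Its worth $g_v$ is at most $z$. We \emph{keep} the tuft if $v$ is an inner vertex of its segment, $g_v>0$, and the tuft has length at most $b$ and at most $\ell$ positive claims. Since $z\le\eps b$, the other tufts have total worth $O(zN+z\nu/\ell+\eps M)$.

Fix a segment, and let $\mu\in\{1+\eps,\,3/2+\eps\}$ be the coefficient of its edges in $W$. Group its kept tufts consecutively, $\ell$ at a time, and turn each group into a link. The $x_i$ are the images of the vertices $v$, and the $P_i$ are the sets claimed by their tufts. The first link starts and the last link ends at the ends of the segment. Each other link starts at the last tuft of the preceding one, where that link ends. A segment without kept tufts gives one link with $m=0$. In total there are at most $4N+\nu/\ell$ links.

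For a stretch of a link, let $\psi$ be $\mu$ times its length in $R$, minus the worths $g_v$ of the tufts included in it. If the stretch from $i$ to $j$ includes only its inner tufts, then $\net(i,j)\le\psi/\mu$, because $\mu\ge1$ and $g_v>0$. Removing $a$ such stretches from the link leaves at most $a+1$ stretches. Each of these has $\psi\ge-z$, since subtrees disjoint from $\cF$ have worth at most $z$. Writing $\psi^*$ for the value of the whole link, we obtain
\[
\omega\le\max_{a\ge0}\Bigl(\frac{\psi^*+(a+1)z}{\mu}-az\Bigr)\le\frac{\psi^*}{\mu}+z.
\]
So if the segment has $\lambda$ links, the distance in $d'$ between the images of its ends is at most
\begin{equation}\label{eq:segment}
\len(\text{segment})-\frac1\mu\sum_{v\text{ kept}}g_v+\lambda(2z+2b).
\end{equation}

\medskip\noindent\textbf{Step 4: the reference $R'$.}
Keep the trees of $\cF$, replace each segment by one edge of the same type and of length~\eqref{eq:segment}, and delete everything else. Contract each core $C$ to a vertex, map it to the point of its cluster, and give it the claim
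\[
q'_C=\max\bigl\{0,\ W(C)-b(1+\nu(C)/\ell)-z\bigr\}.
\]
All other vertices keep their images and get claim zero. Finally, lengthen each edge by $\Delta$ for each of its ends at a contracted core.

By Steps 1 and~3, the new map does not expand edges. A core that avoids the root meets at most one path of single edges, so the single edges still have the required form. Lemma~\ref{lem:cluster}(a), applied to the cores of one color with $q'_C>0$, shows that the claims do not exceed the new prizes. Thus $R'$ is a reference.

The losses in worth are the claims of the scraps, the tufts not kept, the last term of~\eqref{eq:segment}, the deductions in $q'_C$, and the lengthening of edges. By~\eqref{eq:scraps}, each is within the bound stated for $\eta$. This proves (i). For (ii), the length of $R'$ is at most that of the segments and scraps, plus the same additions. Item (iv) holds because $\nu(R')\le N+1+s$.

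For (iii), take a family of subtrees of $R'$. Expand each contracted core, and expand each new edge into its segment with the kept tufts. This gives a family of the same size in $R$. Its worth can only decrease at cores with $W(C)<0$, and by Step~2 the total decrease is at most $2sz$.
\end{proof}

\subsection{Combining the levels}\label{sec:levels}

\begin{theorem}\label{thm:prize}
Given a prize instance in which every vertex is within distance $1$ of the root, one can find in polynomial time a tree $T$ containing the root such that
\[
\val(T)\ge q(R)-\nm R-\eps
\]
for every reference $R$ with $\len(R)\le1$ and $\nu(R)\le n$.
\end{theorem}

\begin{proof}
It suffices to obtain the error $O(\eps)$. We may assume that all prizes are at most $1$. Indeed, cap them at $1$, and at the end join each missing capped vertex to the root. This recovers the whole excess $\sum_v\max\{p_v-1,0\}$, which is at least what a reference loses by the capping.

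Let $c_0=\Delta/z$, which is a constant, and let $m=\lceil c_0/\eps\rceil$. Put $Z_j=(\eps/c_0)\,2^{-(J-j)m}$, where $J\ge1$ is the least integer for which $Z_0\le\eps/n$. At level $j=0,\dots,J-1$, choose a scale $z_j\in\{2Z_j,4Z_j,\dots,Z_{j+1}\}$ and construct $I_{j+1}$ from $I_j$, starting with the given instance $I_0$. In $I_J$, try every set of at most $1/Z_{J-1}$ vertices, join it to the root by a minimum Steiner tree, and keep the best value. Lift this solution to $I_0$ by Lemma~\ref{lem:lift}.

We try all $m^J$ sequences of scales, which is polynomially many. The total prize is at most $n$ at every level, and each move gains at least $Z_0$, so the number of moves is polynomial. All lengths and prizes are polynomially bounded and have a common denominator of polynomial size. Thus the running time is polynomial.

Let $R_0=R$. Given $R_j$, put $\gamma_j=\Gamma_{R_j}(Z_j)-\Gamma_{R_j}(Z_{j+1})$. By~\eqref{eq:gamma}, one of the $m$ available scales has $z_jN(z_j)\le2\gamma_j/m$. Choose this scale, and let $R_{j+1}$, $M_j$ and $\eta_j$ be given by Lemma~\ref{lem:next}. The parameter $\Delta_j=c_0z_j$ then satisfies $\Delta_jN(z_j)\le2\eps\gamma_j$.

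For $j\ge1$ we have $\Delta_j\le c_04^mZ_{j-1}$, and $Z_{j-1}\nu(R_j)\le\eta_{j-1}$ by (iv). So we can fix the constant $\ell$ large enough that the term $O(\Delta_j\nu(R_j)/\ell)$ in $\eta_j$ is at most $\eta_{j-1}/2$ for $j\ge1$, and at most $nZ_0\le\eps$ for $j=0$. Moreover, $\sum_j\Delta_j=O(\eps)$. For $\eta=\sum_j\eta_j$, this gives
\[
\eta\le\frac\eta2+O(\eps)\Bigl(1+\sum_j\gamma_j+\sum_jM_j\Bigr).
\]
By (ii), $\sum_jM_j\le1+\eta$. The quantity $\Gamma_{R_j}(Z_j)-W(R_j)$ is nonnegative and starts at no more than $2$. By (i) and (iii), it decreases by at least $\gamma_j-2\eta_j$ at level $j$. Hence $\sum_j\gamma_j\le2+2\eta$, and we conclude that $\eta=O(\eps)$.

In particular, $\nu(R_J)\le1/Z_{J-1}$. So the solution found in $I_J$ has value at least $W(R_J)\ge W(R_0)-\eta$. Lifting loses $\sum_jz_j=O(\eps)$, and $W(R_0)\ge q(R)-\nm R-\eps$.
\end{proof}

\section{Meeting the quotas piece by piece}\label{sec:buy}

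Put $\sigma=\eps^2/(4(t+2)(t+4))$ and $\rho=\eps\sigma$. In this section, $Y$ is a set of vertices that is already connected to $r$, and every vertex is within distance $\rho$ of $Y$.

Fix a walk system whose forest has length at most $1$. A \emph{witness} for $Y$ is a random set $L$ of stops that is always valid for $Y$ and satisfies
\[
\Ex\,w_i(Y\cup L)\ge k_i\qquad\text{for every }i.
\]
The algorithm knows neither the walk system nor the witness. An \emph{extension} of $Y$ is a set $Y'\supseteq Y$ together with edges that connect $Y'$ to $Y$, and its cost is the length of these edges.

\begin{lemma}\label{lem:oneround}
Given $Y$, one can compute in polynomial time a list of extensions with the following property. For every witness $L$ for $Y$, some extension $Y'$ in the list has a witness $L'$ such that $\Ex\nm{L'}_2\le(1-\eps/2)\,\Ex\nm L_2$, and its cost is at most
\[
\Ex\nm L_{7/4}-\Ex\nm{L'}_{7/4}+O(\eps^2).
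\]
\end{lemma}

\begin{proof}
Contract $Y$ to a root of weight zero, and put $k_i'=k_i-w_i(Y)$. We try all multiples $C$ of $\eps$ up to $2$, and analyze the one with $\Ex\nm L_{3/2}+\eps\le C<\Ex\nm L_{3/2}+2\eps$.

\medskip\noindent\textbf{A mixture of trees.}
We first compute rooted trees $T_1,\dots,T_m$, with $m\le t+2$, and probabilities $\gamma_1,\dots,\gamma_m$ such that
\begin{equation}\label{eq:mix}
\sum_j\gamma_jd(T_j)\le C,\qquad\sum_j\gamma_jw_i(T_j)\ge k'_i\quad\text{for every }i.
\end{equation}
Consider the following system in the variables $\lambda_1,\dots,\lambda_t,\mu\ge0$:
\[
\sum_i\lambda_i\bigl(w_i(T)-k_i'\bigr)-\mu\bigl(d(T)-C\bigr)\le-1\qquad\text{for all rooted trees }T.
\]
At any point we can find a tree for which the left side is nonnegative. If $\mu=0$, take a spanning tree. If $\mu>0$, apply Theorem~\ref{thm:prize} with prizes $\sum_i\lambda_iw_i/\mu$, and average its guarantee over the references that Lemma~\ref{lem:relink} gives for the outcomes of $L$.

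The ellipsoid method~\cite{GLS} therefore finds polynomially many trees whose constraints are already infeasible. Farkas' lemma gives~\eqref{eq:mix}, and a basic solution uses at most $t+2$ trees. For other values of $C$ we abandon the attempt if it fails.

Cut each $T_j$ into pieces by Lemma~\ref{lem:split}(a), and assign each of its non-root vertices to one piece containing it. Let $M_Q$ be the set assigned to a piece $Q$. Buying $Q$ and an edge from it to $Y$ costs at most $d(Q)+\rho\le4\sigma$. The list consists of all ways to buy at most $2+2/\sigma+(t+2)(t+4)$ pieces.

\medskip\noindent\textbf{A random choice of pieces.}
For the analysis, add to each tree one empty piece of cost zero. For each outcome of $L$ and each tree, Lemma~\ref{lem:remove} partitions $L$ into sets $X_Q$, one for each piece of that tree.

Given numbers $a_Q\in[0,1]$, consider the following experiment. Draw $L$, and \emph{select} each piece $Q$ independently with probability $a_Q$. For each selected piece, independently with probability $1-\eps$, remove $X_Q$ from $L$. Let $L'$ be what remains, and let $M$ be the union of the sets $M_Q$ of the selected pieces. Then $L'$ is valid for $Y\cup M$.

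Start with $a_Q=\eps\gamma_j$ for the pieces of $T_j$. Each stop of $L$ is then removed with probability
\[
1-\prod_j\bigl(1-\eps(1-\eps)\gamma_j\bigr)\ge\eps(1-2\eps).
\]
By the second part of~\eqref{eq:share},
\begin{equation}\label{eq:drop}
\Ex\sum_{u\in L\setminus L'}s_\beta(u)\ge\eps(1-2\eps)\,\Ex\nm L_{2\beta-2}\qquad\text{for }\beta\in\{7/4,2\}.
\end{equation}

For $v\notin Y$, let $y_v$ be the total probability of the trees containing $v$. If $v\notin L$, then $v\in M$ with probability at least $\eps(1-\eps)y_v$. If $v\in L$, then $v$ can be missing from $M\cup L'$ only because of a tree that does not contain it. This has probability at most $\eps(1-\eps)(1-y_v)$. By~\eqref{eq:mix},
\begin{align*}
\Ex\,w_i(Y\cup M\cup L')-\Ex\,w_i(Y\cup L)
&\ge\eps(1-\eps)\Bigl(\sum_{v\notin Y}w_i(v)y_v-\Ex\,w_i(L\setminus Y)\Bigr)\\
&\ge\eps(1-\eps)\bigl(k_i-\Ex\,w_i(Y\cup L)\bigr).
\end{align*}
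It follows that $\Ex\,w_i(Y\cup M\cup L')\ge k_i$.

Finally, the expected number of selected pieces is at most $2+2/\sigma$. Their expected cost is at most $\eps\bigl(C+\rho(1+C/\sigma)\bigr)\le\eps\,\Ex\nm L_{3/2}+O(\eps^2)$.

\medskip\noindent\textbf{A fixed choice of pieces.}
We have bounded $t+4$ expectations: the two in~\eqref{eq:drop}, the $t$ weights, the number of pieces, and their cost. For a fixed outcome of $L$, the fate of a vertex depends on at most one piece of each tree, because $L\cap M_Q\subseteq X_Q$. So each expectation is an affine function of the numbers $a_Q$ of one tree when the others are fixed.

Going through the trees one at a time, as in pipage rounding~\cite{AS}, move these numbers to an extreme point that preserves all $t+4$ expectations. At most $(t+2)(t+4)$ numbers remain fractional. Buy every piece with $a_Q>0$, and let $Y'$ be the union of $Y$ and their sets $M_Q$. This extension is in the list, and it costs at most $\eps\,\Ex\nm L_{3/2}+O(\eps^2)$.

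Since $Y'$ always contains $Y\cup M$, the random set $L'$ of the final experiment is a witness for $Y'$. Both claimed inequalities now follow from \eqref{eq:share} and~\eqref{eq:drop}.
\end{proof}

\begin{lemma}\label{lem:buy}
Given $Y$, one can compute in polynomial time an extension that meets all quotas and costs at most $\Ex\nm L_{7/4}+O(\eps\log(1/\eps))$ for every witness $L$ for $Y$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:oneround} for $\lceil(2/\eps)\ln(1/\eps)\rceil$ rounds, trying every extension in every round. Since the number of rounds is constant, this takes polynomial time. One sequence of choices costs at most $\Ex\nm L_{7/4}+O(\eps\log(1/\eps))$ and ends with a set $Y'$ and a witness $L'$ satisfying $\Ex\nm{L'}_2\le2\eps$.

Contract $Y'$ to the root and reduce the quotas by its weights. For each outcome of $L'$, shortcutting the legs gives paths from the root that cover $L'\setminus Y'$, are otherwise disjoint, and have total length at most $\nm{L'}_2$. The average of these trees is feasible for $\LP(\{r\})$. So Lemma~\ref{lem:round} meets the remaining quotas at cost $O(\eps)$. We return the cheapest extension found that meets all quotas.
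\end{proof}

\section{The \texorpdfstring{$(9/5+\eps)$}{(9/5+epsilon)}-approximation}\label{sec:main}

\begin{theorem}\label{thm:main}
Fix $t$ and $\eps>0$. There is a deterministic polynomial-time algorithm that, given $B$ such that some feasible tree has cost at most $B$, returns a feasible tree of cost at most $(9/5+\eps)B$.
\end{theorem}

\begin{proof}
If $B=0$, take all vertices at distance zero from $r$. Otherwise scale so that $B=1$, and let $T^*$ be a feasible tree of cost at most $1$. Let $\rho$ be as in Section~\ref{sec:buy}.

Guess the set $F$ of edges of $T^*$ that cost more than $\rho$. There are at most $1/\rho$ of them. Pay for them and set their costs to zero. Let $c^*=c(T^*)-c(F)$ be the new cost of $T^*$.

Take a maximal set of vertices of $T^*$ that contains $r$ and has pairwise distances greater than $\rho$ in $T^*$. It has at most $1+2/\rho$ elements. Let $H$ be the smallest subtree of $T^*$ containing this set, and let $c_H$ be its new cost. Let $A$ consist of this set and the branching vertices of $H$. Guess $A$, and discard the vertices at distance more than $\rho$ from it, keeping the distances among the others. No vertex of $T^*$ is discarded. Every edge of $T^*$ now costs at most $\rho$, so $A$ is a $\rho$-net.

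The set $A$ divides $H$ into paths. For each of them, take a walk from one end to the other that tours, on its way, the subtrees of $T^*-E(H)$ hanging from its inner vertices. For each $a\in A$, also take a closed walk from $a$ that tours the subtree hanging from $a$. Stop at the first visit to each vertex outside $A$. In this walk system, the set $L$ of all stops is a witness for $A$, and
\[
\nm L_{7/4}\le c_H+\tfrac74(c^*-c_H).
\]

We compute two trees. First, shortcut each walk to its stops, keeping both ends of the walks along $H$. This gives a spanning tree of $V(T^*)$ in which only vertices of $A$ have degree more than two, and whose length is at most $2c^*-c_H$. So Lemma~\ref{lem:round} returns a feasible tree of length at most
\[
2c^*-c_H+O(\eps).
\]
Second, connect $A$ by a minimum spanning tree, which has length at most $c_H$, and apply Lemma~\ref{lem:buy} to $Y=A$. This gives a feasible tree of length at most
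\[
c_H+c_H+\tfrac74(c^*-c_H)+O\bigl(\eps\log(1/\eps)\bigr)=\tfrac74c^*+\tfrac14c_H+O\bigl(\eps\log(1/\eps)\bigr).
\]
Averaging the two bounds with weights $1/5$ and $4/5$ cancels $c_H$. Hence, in the original costs, the better tree costs at most
\[
c(F)+\tfrac95c^*+O\bigl(\eps\log(1/\eps)\bigr)\le\tfrac95+O\bigl(\eps\log(1/\eps)\bigr).
\]
We return the cheapest feasible tree over the polynomially many guesses. Running the algorithm with a smaller $\eps$ gives the stated factor.
\end{proof}

\begin{corollary}\label{cor:main}
Fix $t$ and $\eps>0$. One can compute in deterministic polynomial time a list of feasible trees such that, for every feasible tree $T^*$, some $T$ in the list satisfies
\[
c(T)\le(9/5+\eps)\,c(T^*)\qquad\text{and}\qquad\pi(V\setminus V(T))\le\pi(V\setminus V(T^*)).
\]
In particular, one can find a feasible tree $T$ with
\[
c(T)+(9/5+\eps)\,\pi(V\setminus V(T))\le(9/5+\eps)\,\opt .
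\]
\end{corollary}

\begin{proof}
The penalty of $r$ is never paid, so set it to zero, and regard $\pi$ as an integer weight function after scaling it. The cost of $T^*$ lies between the cost of its most expensive edge and $n$ times that cost. So a polynomial set of budgets contains one with $c(T^*)\le B\le(1+\eps)c(T^*)$.

For each budget, run Theorem~\ref{thm:main} with the additional quota $\pi(V(T))\ge\kappa$. Call a run successful if it returns a tree that meets all $t+1$ quotas and costs at most $(9/5+\eps)B$. If $\kappa=0$ is successful, binary search finds an integer $\kappa$ that is successful while $\kappa+1$ is not, and we put its tree in the list. For the right budget, every $\kappa\le\pi(V(T^*))$ is successful. So the value found is at least $\pi(V(T^*))$. Rescaling $\eps$ proves the first statement. For the second, return the tree in the list that minimizes the left side.
\end{proof}

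\section{Final remarks}\label{sec:final}

We have shown that $k$-PCST can be approximated within $9/5+\eps$, and that any fixed number of additional quotas leaves this factor unchanged. The natural goal is to match the best factor for the Steiner tree problem, currently $1.288$~\cite{LZZZ}. We do not reach it.

Our analysis loses in three places. Lemma~\ref{lem:small} compares with an Euler tour and pays $3/2$ for a double edge. A better bound would have to allow for vertices that leave the comparison tree without becoming points of attachment. Lemma~\ref{lem:oneround} applies the same argument a second time, which turns $3/2$ into $7/4$. Finally, the second algorithm pays twice for the subtree $H$, which turns $7/4$ into $9/5$.

The running time is another open point. Lemma~\ref{lem:sparse} is polynomial even when $t$ is part of the input, but the guessing steps put $t$ in the exponent. We do not know whether a factor close to $2$ is possible in time $f(t)\cdot n^{O(1)}$.

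\end{document}
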